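\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb F}\newcommand{\bZ}{\mathbb Z}\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}\newcommand{\bP}{\mathbb P}\newcommand{\bG}{\mathbb G}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}\newcommand{\fd}{\mathfrak d}
\newcommand{\HLT}{H_{\mathrm{LT}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Hom}{Hom}
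\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\pos}{pos}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\JL}{JL}\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Rad}{Rad}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\red}{red}

\begin{document}
\title[Special affinoids for essentially tame representations]{Special affinoids in the Lubin--Tate tower for all essentially tame representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every essentially tame supercuspidal representation of $\GL_n$ over a non-archimedean local field, we construct an affinoid with good reduction in a finite layer of the Lubin--Tate tower, whose middle cohomology realizes the local Langlands and Jacquet--Langlands correspondences for that representation. The reduction is an explicit Artin--Schreier cover of an affine bundle over a Deligne--Lusztig variety of Coxeter type. If the residue characteristic does not divide $n$, this accounts for all supercuspidal representations. It extends results of Yoshida, Boyarchenko--Weinstein, Tokimoto and Onishi on representations of depth zero and minimal admissible pairs.
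\end{abstract}

\maketitle

\section{Introduction}

Deligne--Lusztig varieties of Coxeter type have two kinds of analogues for $\GL_n$ over a local field. The first are the deep level Deligne--Lusztig schemes of \cite{Lus}. Their cohomology was at first accessible only for characters which are as generic as possible at their top level. The orthogonality relations of Chan--Ivanov \cite{CI} and Dudas--Ivanov \cite{DI} lifted this restriction, and the resulting representations have since been analysed in terms of Howe factorizations \cite{Chan,Nie,CO,IN}. Much of the interest in these schemes comes from their relation with the local Langlands correspondence. The analogues of the second kind are the reductions of special affinoids in the Lubin--Tate tower, where that relation is built into the geometry because the Weil group acts. For them the restriction to characters which are generic at the top level has persisted. In this article we remove it, for all tamely ramified elliptic tori.

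Let $k$ be a non-archimedean local field of residue characteristic $p$, with Weil group $W_k$. Let $n\ge 2$, let $G=\GL_n(k)$, and let $D$ be the central division algebra over $k$ of invariant $1/n$. The group $\bG=G\times D^\times\times W_k$ acts on the Lubin--Tate tower $(M_K)_{K\subset G}$ and on $\HLT=\varinjlim_K H^{n-1}_c(M_K,\overline{\mathbb Q}_\ell)$. By \cite{Boy,HT}, every irreducible supercuspidal representation $\pi$ of $G$ satisfies
\begin{equation}\label{eq:NALT}
\Hom_G(\HLT,\pi)\cong \JL(\pi)\boxtimes\rec(\pi)(\tfrac{n-1}2),
\end{equation}
with the normalizations of \cite[\S4]{Mie}. The proofs are global, and do not say where in the tower this cohomology is located.

An essentially tame $\pi$ comes from a character of $L^\times$, for a tamely ramified extension $L/k$ of degree $n$. The Howe factorization of this character gives fields $L\supseteq E_0\supsetneq\dots\supsetneq E_d=k$ and depths $r_0<\dots<r_d$. We call these a \emph{Howe datum} $\fd$, and say that $\pi$ \emph{belongs to} $\fd$ (cf.\ Section \ref{sec:types}). Our main result is the following; see Theorem \ref{thm:main} for the full statement.

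\begin{mainthm}
To every Howe datum $\fd$ are attached a compact open subgroup $K\subset G$ and an open affinoid of $M_K$, stable under a subgroup $\cJ\subset\bG$, with the following properties. Its canonical reduction $Z$ is a finite \'etale cover of $\bA^{n-1}$, given by explicit equations. For every irreducible supercuspidal representation $\pi$ of $G$,
\[
\Hom_G\bigl(\cInd_{\cJ}^{\bG}H^{n-1}_c(Z),\pi\bigr)\cong
\begin{cases}\JL(\pi)\boxtimes\rec(\pi)(\frac{n-1}2)&\text{if $\pi$ belongs to $\fd$,}\\ 0&\text{otherwise.}\end{cases}
\]
In the first case the isomorphism is induced by the inclusion of the affinoid in the tower.
\end{mainthm}

There is no condition on $p$, on the residue field, or on the characteristic of $k$. If $p\nmid n$, every supercuspidal representation belongs to a Howe datum, so the whole supercuspidal part of $\HLT$ comes from affinoids with good reduction. A systematic study of such affinoids was proposed by Weinstein \cite{Wei10}. To our knowledge, the essentially tame representations treated before are, up to twist, those with $d=0$ and those with $d=1$ and $E_0=L$. In the second case the known general constructions take place at infinite level. We list the earlier results in Remark \ref{rem:known}.

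As in \cite{SW,IW}, we view a point of the tower as a matrix of meromorphic functions on the Fargues--Fontaine curve. The affinoids of \cite{BW,IT1,Tok,Oni} are cut out by bounds on such coordinates. Ours lies over a polydisc $\bD$ in the Gross--Hopkins period space. Once the period is fixed, the matrix satisfies a linear equation, and a counting argument reduces the structure group of the tower over $\bD$ to the Bushnell--Kutzko group $J$ (Section \ref{sec:structure}). The main difficulty is that the layers of a Howe factorization interact. For odd depths this leads to radii involving the numbers $1/(1+q^{i})$, for which a maximum principle shows that the interaction disappears in the reduction (Section \ref{sec:minors}). For even depths the interaction survives, and gives a family of Gauss sums over a Deligne--Lusztig variety. We prove that this family is constant (Section \ref{sec:quadratic}). To pass from $Z$ to the tower we follow Mieda's idea \cite{Mie} of using the map $H_c\to H$ (Section \ref{sec:cohomology}).

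The construction of the affinoid and the computation of $Z$ and its cohomology are local. The last step uses \eqref{eq:NALT} and the dimension of $\JL(\pi)$, so we do not obtain a new proof of \eqref{eq:NALT}. We do not treat representations which are not essentially tame.

\section{Setup and preliminaries}

\subsection{Some notation}
Let $\bF_q$ be the residue field of $k$. Let $C$ be a completed algebraic closure of $k$, with residue field $\bF$. We identify elements of $\bF$ with their Teichm\"uller lifts, and varieties over $\bF$ with their perfections. Cohomology and representations have coefficients in $\overline{\mathbb Q}_\ell$, with $\ell\ne p$, and $H^i_!$ denotes the image of $H^i_c\to H^i$. Fix a non-trivial character $\psi$ of $\bF_q$. For a function $\Phi$ on a variety, $\cL(\Phi)$ is the associated Artin--Schreier sheaf. It satisfies $\cL(\Phi^q)\cong\cL(\Phi)$.

Let $L\subset C$ be a tamely ramified extension of $k$ of degree $n=ef$, with residue degree $f$, and put $Q=q^f$. Choose a uniformizer $\varpi$ of $L$ such that $\varpi^e$ is a uniformizer of $k$ times an element of $\bF^\times$. Every field between $k$ and $L$ has a uniformizer in $\bF^\times\varpi^{\bZ}$. We normalize the valuation $v$ of $C$ by $v(\varpi)=1$.

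Let $\breve L$ be the completed maximal unramified extension of $L$. Let $\Gamma$ be the group of continuous $k$-automorphisms $\gamma$ of $\breve L$ which act on $\bF$ by $x\mapsto x^{q^{\deg\gamma}}$ for some integer $\deg\gamma$. Then $\gamma(\varpi)=\zeta_\gamma\varpi$ with $\zeta_\gamma\in\bF^\times$, and $\gamma\mapsto\zeta_\gamma$ identifies the elements of degree $0$ with the $e$-th roots of unity. The group $\Gamma$ acts transitively on $I=\Hom_k(L,\breve L)$. We write $1\in I$ for the inclusion. Its stabilizer is generated by an element $\varphi$ of degree $f$. For $\alpha=\gamma1$, let $\pos\alpha\in\{0,\dots,f-1\}$ be the residue of $\deg\gamma$ modulo $f$. For $a\in\bZ$ let $\|a\|$ be the distance from $a$ to $f\bZ$, and put $\|\alpha\|=\|\pos\alpha\|$.

An $I\times I$ matrix $h$ is \emph{equivariant} if $\gamma(h_{\alpha\beta})=h_{\gamma\alpha,\gamma\beta}$ for all $\gamma\in\Gamma$. It is then determined by its first row. The equivariant matrices over $\breve L$ form the algebra $\End_k(L)$, and we take $G=\End_k(L)^\times$.

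\subsection{Howe data and types}\label{sec:types}

\begin{Def}
A \emph{Howe datum} $\fd$ consists of a field $L$ as above, subfields $L\supseteq E_0\supsetneq\dots\supsetneq E_d=k$ with $L/E_0$ unramified, and integers $0<r_0<\dots<r_d$ with $r_j\in v(E_j^\times)$. We write $\Aut\fd$ for the group of $k$-automorphisms of $L$ preserving every $E_j$.
\end{Def}

Fix such a datum. Put $m=[L:E_0]$, let $\bF_{q_j}$ be the residue field of $E_j$, and put
\[
I_j=\{\alpha\in I:\alpha|_{E_j}=\mathrm{id}\},\qquad S_j=I_{j+1}\smallsetminus I_j\quad(j<d).
\]
Set $r(\alpha,\beta)=0$ if $\alpha$ and $\beta$ agree on $E_0$, and $r(\alpha,\beta)=r_j$ if they agree on $E_{j+1}$ but not on $E_j$. This function is symmetric, $\Gamma$-invariant, and satisfies the ultrametric inequality. Put $r(\alpha)=r(1,\alpha)$. The classes of the relation $r(\alpha,\beta)=0$ are called \emph{blocks}. As $L/E_0$ is unramified, $\pos$ is injective on each block. Define
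\begin{align*}
J&=\{g\in G: v(g_{\alpha\beta})\ge r(\alpha,\beta)/2,\ v(\det g)=0\},\\
J^1&=\{g\in J: v((g-1)_{\alpha\beta})>0\},\qquad
H^1=\{g\in J: v((g-1)_{\alpha\beta})>r(\alpha,\beta)/2\},
\end{align*}
where the inequalities are imposed for all $\alpha,\beta$. Then
\begin{equation}\label{eq:index}
J/J^1\cong\GL_m(\bF_{q_0}),\qquad [J^1:H^1]=\prod_{j<d,\ r_j\text{ even}}Q^{|S_j|}.
\end{equation}

For any $I\times I$ matrix $h$, let $\Delta_j(h)$ be its principal minor on $I_j$. If $g,g'\in J$ and one of them lies in $H^1$, then $v(\Delta_j(gg')-\Delta_j(g)\Delta_j(g'))>r_j$. Hence $\Delta_j$ defines a homomorphism from $H^1$ to $\cO_{E_j}^\times/\{x:v(x-1)>r_j\}$, invariant under conjugation by $J$. Let $K$ be the intersection of the kernels for $0\le j\le d$. It is an open normal subgroup of $J$.

Every character of $H^1/K$ can be written as
\begin{equation}\label{eq:theta}
\theta=\prod_{j=0}^d\chi_j\circ\Delta_j,
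\end{equation}
with characters $\chi_j$ of the above quotients. There are $b_j\in E_j$ with $v(b_j)\ge-r_j$ such that $\chi_j(1+x)=\psi(\Tr_{\bF_{q_j}/\bF_q}\overline{b_jx})$ for $v(x)\ge r_j$. For $j<d$, we call $b_j$ \emph{generic} if $v(\alpha(b_j)-b_j)=-r_j$ for all $\alpha\in S_j$. We call $\theta$ \emph{generic} if it has an expression \eqref{eq:theta} with $b_0,\dots,b_{d-1}$ generic. An irreducible supercuspidal representation \emph{belongs to} $\fd$ if it contains a generic character of $H^1/K$.

Generic characters are the simple characters attached to Howe factorizations. We use the following standard facts; see \cite{Howe,Moy}, \cite[Ch.~5, 6]{BK} and \cite[\S\S1--2]{BH05}, and \cite{May} for the comparison of the two languages.

\begin{prop}\label{prop:types}
\begin{itemize}
\item[(i)] An irreducible supercuspidal representation is essentially tame if and only if it belongs to some Howe datum. This always holds if $p\nmid n$.
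\item[(ii)] Let $\theta$ be generic. There is a unique irreducible representation of $J^1$ containing $\theta$. It has dimension $[J^1:H^1]^{1/2}$. Let $\kappa$ be a $\beta$-extension of it to $J$. The irreducible representations of $J$ containing $\theta$ are the $\kappa\otimes\sigma$, with $\sigma$ an irreducible representation of $\GL_m(\bF_{q_0})$.
\item[(iii)] If an irreducible supercuspidal $\pi$ contains the generic character $\theta$, then its $\theta$-isotypic subspace is isomorphic to $\kappa\otimes\sigma$, with $\sigma$ irreducible and cuspidal. All generic characters of $H^1/K$ in $\pi$ are conjugate under $\Aut\fd$. As $\mathrm{Gal}(L/E_0)$ fixes them, there are at most $|\Aut\fd|/m$.
\end{itemize}
\end{prop}

\subsection{Functions on the Fargues--Fontaine curve}
We refer to \cite{FF} for the following. Choose $\varpi^\flat\in C^\flat$ with $(\varpi^\flat)^\sharp=\varpi$, and a compatible system of rational powers of it. This defines rational powers of $\varpi$ in $C$, and of the Teichm\"uller lift $\omega=[\varpi^\flat]$. Let $B$ be the completion of $W_{\cO_L}(\cO_{C^\flat})[1/\varpi,1/\omega]$ for the Gauss valuations
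\[
v_t\Bigl(\sum_i[c_i]\varpi^i\Bigr)=\min_i\bigl(i+t\,v(c_i)\bigr),\qquad t>0 .
\]
These extend to the fraction field of $B$. Put $v_*=\inf_t v_t$. The ring $B$ contains $\breve L$, and $\Gamma$ acts on it with $\gamma[c]=[c^{q^{\deg\gamma}}]$. Thus $v_t(\gamma F)=v_{q^{\deg\gamma}t}(F)$. Let $\ev\colon B\to C$ be Fontaine's map, that is, evaluation at the point $x_C$ given by the untilt $C$. Put $z=\omega/\varpi$. Then $v_t(z)=t-1$, and $1-z$ has a simple zero at $x_C$.

We write ``$F\equiv F'$ at $t$, in degree $\eta$'' if $v_t(F-F')>\eta$, and use similar notation in $C$. If $F'$ is an element of $\bF$ times a displayed function, the degree is understood to be the valuation of that function.

The Lubin--Tate period $\tau=\sum_{i\in\bZ}[c^{Q^{-i}}]\varpi^i$, for a suitable $c$ with $v(c)=1/(Q-1)$, satisfies $\varphi\tau=\varpi\tau$. Its zeros are simple and form the $\varphi$-orbit of $x_C$. We have $\tau\equiv[c](1-z)$ at every $t\in(1/Q,Q)$. Put
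\[
\cN=\tau^{-1}B,\qquad \Res F=\ev((1-z)F)\quad(F\in\cN).
\]
If $\gamma1\neq1$, the leading part of $\gamma\tau$ at $t=1$ is a monomial, or a monomial times $1-\zeta z$ with $\zeta\ne1$ in $\bF$. Here we use tameness. Consequently
\begin{equation}\label{eq:ev}
v(\Res F)\ge v_1(F),\qquad v(\ev\gamma F)\ge v_1(\gamma F)\qquad(F\in\cN,\ \gamma1\ne1).
\end{equation}

For $t$ in a compact interval, any $F\in\cN$ can be approximated arbitrarily well by a finite sum of \emph{terms} $F_i=[c_i]\varpi^i/\tau$. All our estimates concern a compact interval and a finite precision, so we argue as if $F=\sum F_i$. Then $v_t(F)=\min_i v_t(F_i)$, and for some $l_i$ we have
\begin{equation}\label{eq:terms}
v_t(F_i)=i+l_it\ \text{ on }[1,Q],\qquad v_t(F_i)=i+1+(l_i-1)t\ \text{ on }[1/Q,1].
\end{equation}
In particular $v_t(F)$ is concave on $[1,Q]$.

\begin{lm}\label{lm:newton}
Let $F\in\cN$.
\begin{itemize}
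\item[(i)] For $1\le t\le Q$ we have $v_t(F_i)\ge t\,v_1(F_i)$ if $i\le0$, and $v_t(F_i)\ge1-\frac tQ(1-v_Q(F_i))$ if $i\ge1$.
\item[(ii)] We have $v(\Res F_0)=v_1(F_0)$. If $\Res F_0\equiv x\varpi^\eta$, then $F_0\equiv x\omega^\eta/(1-z)$ at every $t\in(1/Q,Q)$. If $v_*(F)\ge\varepsilon$ with $0<\varepsilon<1$, then $v_1(F-F_0)>\varepsilon$. If $v_*(F)\ge1/Q$, then $v_1(F-F_0)>1/2$.
\item[(iii)] If $v_*(F)\ge0$, there are $a^\pm\in\bF$ such that $F\equiv(a^+-a^-z)/(1-z)$ in degree $0$ at every $t\in(1/Q,Q)$.
\item[(iv)] Suppose $v_*(F)\ge0$ and $\ev(\gamma F)=0$, where $t_0=q^{\deg\gamma}$ lies in $[q,Q/q]$. Then $v_t(F)\ge\min\{\frac12,\frac t{t_0}(1-\frac{t_0}Q)\}$ for $q\le t\le Q/q$.
\end{itemize}
\end{lm}
\begin{proof}
Part (i) is immediate from \eqref{eq:terms}. The first two claims of (ii) follow from $\tau\equiv[c](1-z)$. Suppose $v_*(F)\ge\varepsilon$ with $0\le\varepsilon<1$. Using \eqref{eq:terms} at $t=Q$ and at $t=1/Q$ we get
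\[
v_1(F_i)\ge1-\frac{1-\varepsilon}Q\quad(i\ge1),\qquad v_1(F_i)\ge Q\varepsilon+(Q-1)(-i-1)\quad(i\le-1).
\]
This proves the rest of (ii). For $\varepsilon=0$ it shows that only $F_0$ and $F_{-1}$ can have $v_1=0$. A term with $v_1>0$ has $v_t>0$ on $(1/Q,Q)$, and (iii) follows.

In (iv), for $q\le t\le Q/q$, the terms with $i\le-1$ have $v_t\ge t-1\ge1$, and those with $i\ge1$ have $v_t\ge1-t/Q\ge1/2$. So the vanishing of $\ev(\gamma F)$ forces $v_{t_0}(F_0)\ge1-t_0/Q$. Finally, $v_t(F_0)$ is proportional to $t$.
\end{proof}

\begin{lm}\label{lm:invariant}
Let $F\in\cN$ be fixed by $\varphi$. If $v_*(F)\ge s\in\bZ$ and $F\equiv a\varpi^s$ for $1<t<Q$, then $\Res F\equiv(a-a^Q)\varpi^s$, and $a=0$ if and only if $v_*(F)>s$. In all cases there is $c\in L$ with $v_*(F-c)\ge v(\Res F)$.
\end{lm}
\begin{proof}
Periodicity and concavity give $v_*(F)=v_1(F)$. In Lemma \ref{lm:newton}(iii) for $\varpi^{-s}F$, invariance gives $a^-=(a^+)^Q$. This proves the first claim. If $v_*(F)<v(\Res F)$, then $s=v_*(F)$ is an integer by Lemma \ref{lm:newton}(ii), and $a\in\bF_Q$. Subtract $a\varpi^s$ and repeat.
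\end{proof}

We shall also apply this lemma to $E_j$ in place of $L$. This replaces $z$ by $z^{e_j}$, where $e_j$ is the ramification index of $L/E_j$, and so multiplies $\Res$ by the unit $e_j$.

\subsection{The Lubin--Tate tower}\label{sec:tower}
Let $X$ be the Fargues--Fontaine curve of $C^\flat$ and $k$. Let $\cE$ be the direct image of $\cO(x_C)$ under $X\otimes_kL\to X$. It is the stable bundle of slope $1/n$, and $D=\End\cE$. Let $M=\varprojlim M_K$ be the Lubin--Tate space at infinite level over $C$, with all its components. It classifies injections $\cO_X\otimes_kL\to\cE$ with cokernel supported at $x_C$; see \cite[\S6]{SW}, and \cite[\S2]{Wei16} for the description by determinants in either characteristic.

In coordinates, $\Hom(\cO_X\otimes L,\cE)$ is the space $\cV$ of equivariant matrices with first row in $\cN$, and
\[
M(C)=\{h\in\cV:\det h\in k^\times\}.
\]
The group $G$ acts on the right. The identity matrix is a point with complex multiplication by $L$. By concavity, for $h\in\cV$ and a $\Gamma$-stable set $\Omega\subset I\times I$,
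\begin{equation}\label{eq:firstrow}
\min_{(\alpha,\beta)\in\Omega}v_*(h_{\alpha\beta})=\min_{(1,\beta)\in\Omega}v_1(h_{1\beta}).
\end{equation}

The fibre of $h$ at $x_C$ is the matrix $P(h)=\ev(\diag(1-z,1,\dots,1)h)$. For $h\in M(C)$ it has rank $n-1$. The Gross--Hopkins period of $h$ is the point $\lambda=(\lambda_\alpha)\in\bP^{n-1}(C)$ with $\lambda P(h)=0$. When $\lambda_1=1$ this equation reads
\begin{equation}\label{eq:linear}
\Res h_{1\beta}+\sum_{\alpha\ne1}\lambda_\alpha\ev(h_{\alpha\beta})=0\qquad(\beta\in I).
\end{equation}
The period map $M\to\bP^{n-1}$ is a $G$-torsor, \'etale at each finite level \cite{HG}. In particular, for every $\lambda$ the space $\cT_\lambda=\{h\in\cV:\lambda P(h)=0\}$ equals $h_0\End_k(L)$ for some $h_0\in M(C)$.

The algebra $D$ consists of the equivariant matrices $g'$ whose entries have the form $g'_{\gamma1,\delta1}=c\,\delta(\tau)/\gamma(\tau)$ with $c\in\breve L$. We call $v(c)+(\deg\delta-\deg\gamma)/f$ the \emph{size} of this entry. The valuation of $g'$ in $D$ is the least size of an entry. Let $J^1_D$ (resp.\ $H^1_D$) be the group of those $g'$ for which every entry $(g'-1)_{\alpha\beta}$ has positive size which is at least (resp.\ greater than) $r(\alpha,\beta)/2$. Put
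\[
n_j=\#\{\alpha\in S_j:\pos\alpha\equiv fr_j/2\bmod f\},\qquad n_D=[J^1_D:H^1_D]^{1/2}=\prod_{j<d}Q^{n_j/2}.
\]
By \cite{BH11}, the admissible pairs of an essentially tame $\pi$ and of $\JL(\pi)$ differ by a tamely ramified character. The construction there of the representation of $D^\times$ attached to a pair therefore gives
\begin{equation}\label{eq:dimJL}
\dim\JL(\pi)=[D^\times:L^\times J^1_D]\cdot n_D\qquad\text{if $\pi$ belongs to $\fd$.}
\end{equation}

\section{Special affinoids}

\subsection{The space $\cA$}
For $i\in\bZ$ put $\varepsilon_i=1/(1+q^{|i|})$. For an integer $r\ge0$ and for $\alpha\in I$, put
\[
\mu(r)=\begin{cases}s&\text{if }r=2s,\\ s+1/Q&\text{if }r=2s+1,\end{cases}\qquad
\rho_\alpha=\begin{cases}s&\text{if }r(\alpha)=2s,\\ s+\varepsilon_{\|\alpha\|}&\text{if }r(\alpha)=2s+1.\end{cases}
\]
Write $\mu(\alpha,\beta)=\mu(r(\alpha,\beta))$. Then $\rho_\alpha\ge\mu(1,\alpha)$. Since $\mu$ is strictly increasing,
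\begin{equation}\label{eq:triangle}
\mu(\alpha,\beta)\le\mu(\alpha,\alpha')+\mu(\alpha',\beta),
\end{equation}
with strict inequality unless $\alpha'$ lies in the block of $\alpha$ or of $\beta$.

\begin{Def}
Let $\bD\subset\bP^{n-1}$ be the closed polydisc $\lambda_1=1$, $v(\lambda_\alpha)\ge\rho_\alpha$. Its reduction is $\bA^{n-1}$, with coordinates $x_\alpha$ given by $\lambda_\alpha\equiv x_\alpha\varpi^{\rho_\alpha}$. Let $\cA(C)$ be the set of $h\in M(C)$ with period in $\bD$, with $v(\det h)=0$, and with $v_*(h_{\alpha\beta})\ge\mu(\alpha,\beta)$ for all $\alpha,\beta$.
\end{Def}

\subsection{The varieties $Z_0$ and $Z^\natural$}\label{sec:varieties}
In this subsection $z$ is a variable. For an even number $r=2s$ among $0,r_0,\dots,r_{d-1}$, let $V_r$ be the additive group of matrices $N$ over $\bF(z)$, supported on the pairs with $r(\alpha,\beta)=r$, such that:
\begin{itemize}
\item if $\pos\alpha\ne0$, the row $\alpha$ is constant; if $\alpha=\gamma1$ with $\deg\gamma=0$, it is regular on $\bP^1$ except for at most a simple pole at $\zeta_\gamma$;
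\item $N_{\gamma\alpha,\gamma\beta}(z)=\zeta_\gamma^sN_{\alpha\beta}(\zeta_\gamma^{-1}z)$ if $\deg\gamma=0$;
\item $N_{\gamma\alpha,\gamma\beta}(\infty)=\zeta_\gamma^sN_{\alpha\beta}(0)^q$ if $\deg\gamma=1$.
\end{itemize}
The coordinates $a_\beta=N_{1\beta}(0)$, for $r(\beta)=r$, identify $V_r$ with an affine space. Indeed,
\begin{equation}\label{eq:coords}
N_{1\beta}=\frac{a_\beta-a_{\varphi^{-1}\beta}^Q\,z}{1-z},\qquad N_{\gamma1,\gamma\beta}=\zeta_\gamma^s\,a_\beta^{q^{\deg\gamma}}\quad(0<\deg\gamma<f).
\end{equation}
Put $\widetilde N=\diag(1-z,1,\dots,1)N$ and $P(N)=\widetilde N(1)$.

Let $Y\subset V_0$ consist of those $A$ for which $\Delta_0(A)$ is a non-zero constant. After a linear change of coordinates given by a basis of $\bF_Q$ over $\bF_{q_0}$, the block of $A(0)$ on $I_0$ is a Moore matrix, and $Y$ is given by
\[
\det\bigl(T_l^{q_0^i}\bigr)_{0\le i,l<m}^{\,q_0-1}=(-1)^{m-1}.
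\]
So $Y$ is the Deligne--Lusztig variety of Coxeter type for $\GL_m(\bF_{q_0})$ \cite[\S2.2]{DL}. This group acts by right multiplication, as the group of invertible constant matrices in $V_0$. For $A\in Y$ there is a unique row vector $x^0=(x_\alpha)_{\alpha\in I_0}$ with $x_1=1$ and $x^0P(A)=0$. The map $A\mapsto x^0$ makes $Y$ a $\GL_m(\bF_{q_0})$-torsor over $\bA^{m-1}$. Let $\nu$ be the first column of $A(0)^{-1}$. All blocks of $P(A)$ other than the one on $I_0$ are invertible. On $I_0$, Cramer's rule gives
\begin{equation}\label{eq:cramer}
\bigl((1-z)\widetilde A^{-1}\bigr)(1)=\nu\,x^0 .
\end{equation}

For $j<d$ we now define two maps $x,u\colon Y\times V_{r_j}\to\bA^{S_j}$, additive in the second variable. If $r_j$ is even, they are determined by
\[
x^0P(N)+xP(A)=0,\qquad u=P(N)\nu .
\]
If $r_j=2s+1$ is odd, we put $V_{r_j}=\bA^{S_j}$, with coordinates $x_\alpha$, and
\[
u_\alpha=-\sum_{\substack{\gamma1=\alpha\\ |\deg\gamma|\le f/2}}c_\gamma\,x_{\gamma^{-1}1}^{q^{\deg\gamma}},\qquad
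c_\gamma=\begin{cases}\zeta_\gamma^s&\text{if }\deg\gamma>0,\\ \zeta_\gamma^{s+1}/(\zeta_\gamma-1)&\text{if }\deg\gamma=0,\\ -\zeta_\gamma^{s+1}&\text{if }\deg\gamma<0.\end{cases}
\]
This sum has two terms if $\pos\alpha=f/2$, and one term otherwise. For either parity put
\[
\Phi_j=-\sum_{\alpha\in S_j}x_\alpha u_\alpha .
\]

Let $Z_0=Y\times\prod_{j<d}V_{r_j}$. The functions $x_\alpha$ map it to $\bA^{n-1}$. For $N\in V_{2s}$, the $\beta$-th entry of $x^0P(N)$ is
\begin{equation}\label{eq:system}
a_\beta-a_{\varphi^{-1}\beta}^Q+\sum_{\gamma1\in I_0,\ 0<\deg\gamma<f}x_{\gamma1}\,\zeta_\gamma^s\,a_{\gamma^{-1}\beta}^{q^{\deg\gamma}} .
\end{equation}
By \eqref{eq:index}, it follows that $Z_0\to\bA^{n-1}$ is finite \'etale of degree $[J:H^1]$. Finally choose $\varpi_j\in E_j$ of valuation $r_j$, and let $\zeta_j$ be the residue class of $\varpi^{r_j}/\varpi_j$. Let $Z^\natural\to Z_0$ be the Artin--Schreier cover
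\begin{equation}\label{eq:AS}
y_j-y_j^{q_j}=e_j\zeta_j\Phi_j\qquad(0\le j<d).
\end{equation}

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $\fd$ be a Howe datum.
\begin{itemize}
\item[(i)] $\cA(C)$ is the set of $C$-points of a quasi-compact open subspace $\cA\subset M$, which is a $J$-torsor over $\bD$. The preimage of $\bD$ in $M$ is the disjoint union of the $\cA g$ for $g\in J\backslash G$.
\item[(ii)] The open affinoid $\cA/K\subset M_K$ has good reduction. Its canonical reduction $Z$ is a $J/K$-torsor over $\bA^{n-1}$, and is open and closed in a disjoint union of copies of $Z^\natural$.
\item[(iii)] Let $\cJ\subset\bG$ be the group of elements which preserve $\cA$ and normalize $K$. Let $\pi$ be an irreducible supercuspidal representation of $G$. If $\pi$ belongs to $\fd$, the natural map
\begin{equation}\label{eq:restriction}
\Hom_G(\HLT,\pi)\longrightarrow\Hom_G\bigl(\cInd_{\cJ}^{\bG}H^{n-1}_c(Z),\pi\bigr)
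\end{equation}
is an isomorphism of representations of $D^\times\times W_k$. Otherwise its target is zero.
\end{itemize}
\end{thm}

In (iii) we identify the cohomology of $Z$ with that of $\cA/K$, with or without compact supports. This is possible because the reduction is good, and it is compatible with the maps $H_c\to H$; see \cite{Hub} and \cite[\S2]{Mie}.

\begin{rem}\label{rem:known}
Affinoids whose reductions realize the two correspondences were known in the following cases.
\begin{itemize}
\item[(i)] Depth zero, by Yoshida \cite{Yos}. For $d=0$ we recover his variety $Y$.
\item[(ii)] $n=2$ and $p$ odd, by Weinstein \cite{Wei16}.
\item[(iii)] Minimal admissible pairs, that is $d=1$ and $E_0=L$, at infinite level. This is due to Boyarchenko--Weinstein \cite{BW} for $L/k$ unramified, following \cite{Wei10}; to Imai--Tsushima \cite{IT1} and Tokimoto \cite{Tok} for $L/k$ totally ramified; and to Onishi \cite{Oni} for composites of the two.
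\item[(iv)] Simple supercuspidal representations with $p\mid n$, by Imai--Tsushima \cite{IT2}. These are not covered by Theorem \ref{thm:main}.
\end{itemize}
In another direction, Takaya \cite{Tak} constructs special affinoids around unramified CM points of more general local Shimura varieties, with Heisenberg Deligne--Lusztig varieties as reductions.
\end{rem}

\begin{rem}
Let $n=2$, $d=1$ and $r_0$ odd. For $L/k$ unramified, \eqref{eq:AS} becomes $y-y^{q^2}=x^{1+q}-x^{1+1/q}$, whose components are Hermitian curves. For $L/k$ ramified it becomes $y-y^q=cx^2$ with $c\neq0$. These are the curves of positive depth in \cite{Wei16}.
\end{rem}

\section{Reduction of the structure group}\label{sec:structure}

\subsection{The fibres of $\cA$}

\begin{prop}\label{prop:orbit}
For every $\lambda\in\bD(C)$, the points of $\cA(C)$ with period $\lambda$ form one $J$-orbit.
\end{prop}
\begin{proof}
By \eqref{eq:triangle}, the matrices with $v_*(h_{\alpha\beta})\ge\mu(\alpha,\beta)$ form a ring $\mathfrak J$. By the Cayley--Hamilton theorem it is closed under taking adjugates. The group $J$ consists of the $g\in G\cap\mathfrak J$ with $v(\det g)=0$. So for $h\in\cA(C)$ and $g\in G$, we have $hg\in\cA(C)$ if and only if $g\in J$. It remains to find one point above $\lambda$.

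The function $|h|=\min_{\alpha,\beta}(v_*(h_{\alpha\beta})-\mu(\alpha,\beta))$ is an additive norm on the $k$-vector space $\cT_\lambda$, which has dimension $n^2$. Let $\mathrm{gr}^s$, for $s\in\mathbb R$, be its graded pieces. Since a uniformizer of $k$ has valuation $e$,
\begin{equation}\label{eq:count}
\prod_{0\le s<e}\#\mathrm{gr}^s=q^{n^2}=Q^{en}.
\end{equation}
Suppose $|h|\ge s$, and consider \eqref{eq:linear} in degree $s+\mu(1,\beta)$. By \eqref{eq:ev} and \eqref{eq:triangle}, only those $\alpha$ which lie in $I_0$ or in the block of $\beta$ contribute.

First let $\beta\in I_0$. If $s\notin\bZ$, Lemma \ref{lm:newton}(i) gives $v_1(h_{\alpha\beta})>s$ for $\alpha\in I_0\smallsetminus\{1\}$, because $\pos\alpha\ne0$. Hence $v(\Res h_{1\beta})>s$. By Lemma \ref{lm:newton}(ii) and \eqref{eq:firstrow}, all entries in the diagonal blocks of $h$ have $v_*>s$. If $s\in\bZ$, write $h_{1\beta}\equiv a_\beta\varpi^s$ for $1<t<Q$. By Lemma \ref{lm:newton}(iii), the expressions \eqref{eq:system} for $\beta\in I_0$ vanish. This system has $Q^m$ solutions, and if all $a_\beta$ are zero, the diagonal blocks again have $v_*>s$.

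Now restrict to the subgroup of $\mathrm{gr}^s$ on which the diagonal blocks have $v_*>s$. There only $\alpha\in I_0$ contributes to \eqref{eq:linear}, for every $\beta$. So the same argument applies to each $S_j$. The leading parts of the entries $h_{1\beta}$, $\beta\in S_j$, vanish if $s+\mu(r_j)\notin\bZ$, and there are at most $Q^{|S_j|}$ possibilities for them otherwise. Thus
\[
\#\mathrm{gr}^s\le Q^{\#\{\beta\in I\,:\,s+\mu(1,\beta)\in\bZ\}}.
\]
The product of these bounds over $0\le s<e$ is $Q^{en}$. By \eqref{eq:count}, all of them are attained. For $s=0$ this implies that every $A\in V_0$ with $x^0P(A)=0$ is the leading part of some $h\in\cT_\lambda\cap\mathfrak J$. Take $A\in Y$. Then $\det h\in k$ is a unit, so $h\in\cA(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The description in Section \ref{sec:tower} holds in families. The space $\cV$ is a perfectoid open polydisc, and the locus $v_*(h_{\alpha\beta})\ge0$, $v(\det h)=0$ in $M$ is contained in an affinoid perfectoid open subspace $\mathrm{Spa}(R,R^+)$. On it, approximate $\tau h_{1\beta}$ at $t=1$ by a finite sum $\sum[c_i]\varpi^i$ with $c_i\in R^\flat$. By \eqref{eq:firstrow}, the conditions $v_*(h_{\alpha\beta})\ge\mu(\alpha,\beta)$ become finitely many lower bounds on the $v(c_i^\sharp)$. So $\cA$ is a quasi-compact open subspace.

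By Proposition \ref{prop:orbit}, the map $\cA/J\to\bD$ is bijective on $C$-points. It is also quasi-compact, separated and \'etale, so it is an isomorphism.
\end{proof}

This argument also shows that leading coefficients of entries or minors of $h$ are reductions of power-bounded functions, namely of suitable multiples of the $c_i^\sharp$.

\subsection{Good reduction at level $H^1$}

\begin{lm}\label{lm:hensel}
Let $K'\subset J$ be an open subgroup and let $Z'\to\bA^{n-1}$ be finite \'etale. Let $\red\colon\cA(C)\to Z'(\bF)$ be a map over $\bA^{n-1}$, given by reductions of power-bounded functions on $\cA$. Suppose that, for $g\in J$, we have $\red(hg)=\red(h)$ if and only if $g\in K'$. Then $\cA/K'$ has good reduction, and its reduction is open and closed in $Z'$.
\end{lm}
\begin{proof}
Lift $Z'$ to a finite \'etale cover of the formal polydisc, with generic fibre $\mathcal Z'\to\bD$. By density we may take the given functions at some finite level $K''\subset K'$. By Hensel's lemma, $\red$ then lifts uniquely to a morphism $\cA/K''\to\mathcal Z'$ of finite \'etale covers of $\bD$. Its image is open and closed, and the hypothesis identifies the image with $\cA/K'$.
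\end{proof}

\begin{prop}\label{prop:H1}
The affinoid $\cA/H^1$ has good reduction, equal to $Z_0$.
\end{prop}
\begin{proof}
Let $h\in\cA(C)$ and let $r$ be even. By Lemma \ref{lm:newton}(iii) and equivariance, there is $N_r\in V_r$ with $h_{\alpha\beta}\equiv\varpi^{r/2}N_{r,\alpha\beta}(z)$ at $t=1$, in degree $r/2$, whenever $r(\alpha,\beta)=r$. Put $A=N_0$. In degree $r(\beta)/2$, equation \eqref{eq:linear} gives $x^0P(A)=0$, and $x^0P(N_{r_j})+xP(A)=0$ for even $r_j$. Here $x^0$ and $x=(x_\alpha)_{\alpha\in S_j}$ come from the period of $h$. So $\Delta_0(A)$ has no pole. It is non-zero because $\det h$ is a unit, and thus $A\in Y$.

We obtain a map $\cA(C)\to Z_0(\bF)$ over $\bA^{n-1}$. If $g\in J$ has leading parts $g_r\in V_r$, then by \eqref{eq:triangle} the leading parts of $hg$ are $Ag_0$ and $N_rg_0+Ag_r$ for $r>0$. They agree with those of $h$ exactly when $g\in H^1$. Now apply Lemma \ref{lm:hensel} and compare degrees.
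\end{proof}

\section{Estimates for the minors}\label{sec:minors}

The goal of this section is the following result, which explains the choice of the radii $\rho_\alpha$.

\begin{prop}\label{prop:minor}
Let $h\in\cA(C)$ and $j<d$. There is $c\in\cO_{E_j}^\times$ such that $v_*(\Delta_j(h)-c)\ge r_j$ and $c^{-1}\Res\Delta_j(h)\equiv\Phi_j\varpi^{r_j}$. Here $\Phi_j$ is evaluated at the image of $h$ in $Z_0$.
\end{prop}

\subsection{A formula for the residue}\label{sec:residue}
Fix $h$ and $j$, and write $r=r_j$. For $\beta\in I_j$, let $\tilde\nu_\beta\in C$ be the value at $x_C$ of the $(1,\beta)$ cofactor of the $I_j\times I_j$ submatrix of $h$. As in the proof of Proposition \ref{prop:orbit}, $v(\tilde\nu_\beta)\ge\mu(1,\beta)$. Expansion along the first row and \eqref{eq:linear} give
\[
\Res\Delta_j(h)=-\sum_{\alpha\notin I_j}\lambda_\alpha\sum_{\beta\in I_j}\ev(h_{\alpha\beta})\tilde\nu_\beta ,
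\]
which has positive valuation. The function $\Delta_j(h)$ is invariant under the elements of $\Gamma$ fixing $E_j$ pointwise. It has at most simple poles, along the orbit of $x_C$ under these elements. So Lemma \ref{lm:invariant} for $E_j$ gives $c\in\cO_{E_j}$ with $v_*(\Delta_j(h)-c)\ge v(\Res\Delta_j(h))$. This $c$ is a unit, as its residue class is $\Delta_j(A)$. It remains to compute the residue.

Choose Teichm\"uller lifts $\hat\nu_\beta\in B$ with $\ev\hat\nu_\beta=\tilde\nu_\beta/c$. In degree $0$ and at every $t$, the vector $\hat\nu$ is congruent to the vector $\nu$ of Section \ref{sec:varieties}, which is supported on $I_0$. Put
\[
F^\alpha=\sum_{\beta\in I_j}h_{\alpha\beta}\hat\nu_\beta\qquad(\alpha\in I).
\]
These functions have the following properties.
\begin{itemize}
\item[(a)] $v_*(F^\alpha)\ge0$ for all $\alpha$, and $v_*(F^\alpha)\ge\mu(1,\alpha)$ for $\alpha\notin I_j$.
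\item[(b)] $\ev F^\alpha=0$ for $\alpha\in I_j\smallsetminus\{1\}$.
\item[(c)] $v_t(F^\alpha)>0$ for all $t$ if $\alpha\notin I_0$.
\item[(d)] $F^1\equiv1$ at every $t\in(1/Q,Q)$.
\end{itemize}
For (d), note that $\sum_\beta A_{1\beta}(z)\nu_\beta=1$ because $\Delta_0(A)$ is constant, and use Lemma \ref{lm:newton}(iii). Since $2\mu(r+1)>r$, the indices $\alpha\notin I_{j+1}$ do not contribute in degree $r$. Thus
\begin{equation}\label{eq:res}
c^{-1}\Res\Delta_j(h)\equiv-\sum_{\alpha\in S_j}\lambda_\alpha\ev F^\alpha\qquad\text{in degree $r$.}
\end{equation}
So Proposition \ref{prop:minor} follows once we show
\begin{equation}\label{eq:goal}
\ev F^\alpha\equiv u_\alpha\varpi^{r-\rho_\alpha}\qquad(\alpha\in S_j).
\end{equation}
For even $r$ this is clear from the definition $u=P(N)\nu$.

\subsection{Odd depth}
Let $r=2s+1$. The bound (a) is now too weak for \eqref{eq:goal}, and we improve it by a maximum principle. Write $v^i=v_{q^i}$ for $i\in\bZ$. We call $i$ a \emph{pole} of $\alpha\in I$ if $i\equiv-\pos\alpha$ modulo $f$. In this case there is a unique $\delta\in\Gamma$ of degree $i$ with $\delta\alpha=1$, and $\delta F^\alpha\in\cN$. The vector with entry $\delta F^\beta$ in place $\delta\beta$ is a $B$-linear combination of the columns of $h$. So \eqref{eq:linear} gives
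\begin{equation}\label{eq:recursion}
\Res(\delta F^\alpha)=-\sum_{\beta\ne\alpha}\lambda_{\delta\beta}\ev(\delta F^\beta).
\end{equation}
Here $v(\ev\delta F^\beta)\ge v^i(F^\beta)$ by \eqref{eq:ev}. Moreover $r(\delta\beta)=r(\alpha,\beta)$, and $\|\delta\beta\|$ is the distance from $i$ to the set of poles of $\beta$.

\begin{lm}\label{lm:inner}
Let $\beta\in I_j\smallsetminus\{1\}$ and $i\in\bZ$, and let $l$ be the distance from $i$ to the set of poles of $\beta$. Then $\varepsilon_l+v^i(F^\beta)>\varepsilon_i$.
\end{lm}
\begin{proof}
By (a) we may assume $l\ge|i|$. If $\pos\beta=0$, then $l=|i|$ and $\beta\notin I_0$, so the claim follows from (c).

Otherwise let $i_-<0<i_+$ be the poles of $\beta$ next to $0$. The inequality $l\ge|i|$ forces $i_-<i<i_+$. By (b), Lemma \ref{lm:newton}(iv) applies to $\delta F^\beta$, where $\delta\beta=1$ and $\deg\delta=i_-$. It gives
\[
v^i(F^\beta)\ge\min\{1/2,\ a(1-b)\},\qquad a=q^i,\quad b=q^{-i_+}.
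\]
As $\varepsilon_i\le1/2$, we are done unless $a(1-b)<1/2$, in which case $i<0$. Then $a,b\le1/2$ and $l\le i_+-i$, so
\[
\varepsilon_l+a(1-b)\ge\frac{ab}{1+ab}+a(1-b)=a-\frac{a^2b^2}{1+ab}>a-\frac{a^2}{1+a}=\varepsilon_i.\qedhere
\]
\end{proof}

\begin{lm}\label{lm:outer}
For all $\alpha\in S_j$ and $i\in\bZ$ we have $v^i(F^\alpha)\ge s+\varepsilon_i$. If $\delta\alpha=1$ and $\deg\delta=i$, then $\Res(\delta F^\alpha)\equiv-\lambda_{\delta1}\ev(\delta F^1)$ in degree $s+\varepsilon_i$.
\end{lm}
\begin{proof}
Let $\eta\le1$ be maximal such that
\begin{equation}\label{eq:eta}
v^i(F^\alpha)\ge s+\eta\varepsilon_i\qquad\text{for all $\alpha\in S_j$ and $i\in\bZ$.}
\end{equation}
By (a), the left side is at least $s+1/Q$. Hence $\eta>0$. Since $\varepsilon_i\to0$ as $|i|\to\infty$, equality holds in \eqref{eq:eta} for some $(\alpha,i)$ if $\eta<1$.

First suppose that $i$ lies strictly between consecutive poles $i_-$ and $i_+$ of $\alpha$. By Lemma \ref{lm:newton}(i),
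\[
v^i(F^\alpha)-s\ge\min\{q^{i-i_-}\eta\varepsilon_{i_-},\ 1-q^{i-i_+}(1-\eta\varepsilon_{i_+})\}.
\]
The first number exceeds $\eta\varepsilon_i$ because $|i_-|\le|i|+(i-i_-)$. The second exceeds $1/2$. So \eqref{eq:eta} is strict when $i$ is not a pole of $\alpha$.

Now let $i$ be a pole of $\alpha$. We claim that each term of \eqref{eq:recursion} with $\beta\ne1$ has valuation greater than $s+\eta\varepsilon_i$. There are four cases.
\begin{itemize}
\item If $\beta\notin I_{j+1}$, then $v(\lambda_{\delta\beta})\ge s+1$.
\item If $\beta\in I_j\smallsetminus\{1\}$, then $v(\lambda_{\delta\beta})\ge s+\varepsilon_{\|\delta\beta\|}$, and Lemma \ref{lm:inner} applies.
\item If $\beta\in S_j$ and $i$ is not a pole of $\beta$, then \eqref{eq:eta} is strict for $(\beta,i)$.
\item If $\beta\in S_j$ and $i$ is a pole of $\beta$, then $\pos\beta=\pos\alpha$. So $r(\alpha,\beta)>0$ and $v(\lambda_{\delta\beta})>0$, and we use \eqref{eq:eta} for $(\beta,i)$.
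\end{itemize}
The term with $\beta=1$ has valuation at least $s+\varepsilon_{\|i\|}\ge s+\varepsilon_i$.

If $\eta<1$, it follows that $v(\Res\delta F^\alpha)>s+\eta\varepsilon_i$. Lemma \ref{lm:newton}(ii), applied to $\varpi^{-s}\delta F^\alpha$, then shows that \eqref{eq:eta} is strict at the poles as well. This is a contradiction. Hence $\eta=1$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
It remains to prove \eqref{eq:goal} for $r=2s+1$. Here $r-\rho_\alpha=s+1-\varepsilon_{\|\alpha\|}$. For $\gamma$ with $\gamma1=\alpha$, put $F^{(\gamma)}=\varpi^{-s}\gamma^{-1}F^\alpha\in\cN$. We claim that in degree $r-\rho_\alpha$,
\begin{equation}\label{eq:twoterms}
\ev F^\alpha\equiv\sum_{\gamma1=\alpha,\ |\deg\gamma|\le f/2}\ev\gamma\bigl(\varpi^sF^{(\gamma)}_0\bigr).
\end{equation}
If $\pos\alpha=0$, this is Lemma \ref{lm:newton}(ii). Otherwise take $\gamma$ of degree $a\in(0,f)$, and put $F=F^{(\gamma)}$. Then $\varphi F=F^{(\gamma\varphi^{-1})}$ and $\varphi(F_1)=(\varphi F)_0$. Lemma \ref{lm:outer} gives $v_1(F)\ge\varepsilon_a$ and $v_Q(F)\ge\varepsilon_{f-a}$. By Lemma \ref{lm:newton}(i),
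\[
v^a(F_i)\ge q^a\varepsilon_a=1-\varepsilon_a\quad(i\le0),\qquad v^a(F_i)\ge1-\varepsilon_{f-a}\quad(i\ge1).
\]
By Lemma \ref{lm:newton}(ii) for $F$ and $\varphi F$, these inequalities are strict for $i\ne0,1$. As $\varepsilon_{\|\alpha\|}=\max(\varepsilon_a,\varepsilon_{f-a})$, we obtain \eqref{eq:twoterms}.

Now let $\gamma$ occur in \eqref{eq:twoterms}, let $a=\deg\gamma$, and put $x=x_{\gamma^{-1}1}$. Lemma \ref{lm:outer} and (d) give $\Res F^{(\gamma)}\equiv-x\varpi^{\varepsilon_a}$. By Lemma \ref{lm:newton}(ii), $F^{(\gamma)}_0\equiv-x\omega^{\varepsilon_a}/(1-z)$ at $t=q^a$. This is congruent to $-x\omega^{\varepsilon_a}$ if $a>0$, and to $x\varpi\omega^{\varepsilon_a-1}$ if $a<0$. Applying $\gamma$ and $\ev$, we find for either sign of $a$, and also for $a=0$, that
\[
\ev\gamma\bigl(\varpi^sF^{(\gamma)}_0\bigr)\equiv-c_\gamma\,x^{q^a}\varpi^{s+1-\varepsilon_a}.
\]
This proves \eqref{eq:goal}.
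\end{proof}

\subsection{Good reduction at level $K$}\label{sec:levelK}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Put $\Phi_d=0$. Then Proposition \ref{prop:minor} also holds for $j=d$. For each $j$, fix representatives of $\cO_{E_j}^\times/\{x:v(x-1)\ge r_j\}$. For $h\in\cA(C)$, write $\Delta_j(h)=c_j(1+F)$ with $c_j$ a representative and $v_*(F)\ge r_j$. Define $y_j$ by $F\equiv y_j\varpi_j$ for $1<t<q$. As in the proof of (i), the function $c_j$ is locally constant and $y_j$ is the reduction of a power-bounded function. By Lemma \ref{lm:invariant} and Proposition \ref{prop:minor}, $y_j$ satisfies \eqref{eq:AS}, and $y_d\in\bF_q$.

Together with Proposition \ref{prop:H1}, this gives a map from $\cA(C)$ to a disjoint union of copies of $Z^\natural$, indexed by $(c_0,\dots,c_d,y_d)$. If $h$ and $hg$ have the same image, then $g\in H^1$. For $g\in H^1$, $\alpha,\alpha'\in I_j$ and $\beta\notin I_j$ we have $v_*(h_{\alpha\beta}g_{\beta\alpha'})>r_j$. Hence
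\begin{equation}\label{eq:mult}
v_*\bigl(\Delta_j(hg)-\Delta_j(h)\Delta_j(g)\bigr)>r_j .
\end{equation}
So $h$ and $hg$ have the same image if and only if $g\in K$. We conclude by Lemma \ref{lm:hensel}.
\end{proof}

By \eqref{eq:mult}, the pushout of the torsor $Z\to Z_0$ along $\Delta_j$ is induced from the $j$-th cover in \eqref{eq:AS}. So the local system on $Z_0$ attached to a character $\theta$ as in \eqref{eq:theta} is
\begin{equation}\label{eq:Ltheta}
\cL_\theta=\bigotimes_{j<d}\cL\bigl(\pm e_j\overline{b_j\varpi^{r_j}}\,\Phi_j\bigr),
\end{equation}
where the sign depends only on conventions and plays no role.

\section{Quadratic sheaves}\label{sec:quadratic}

Fix $j<d$, put $r=r_j$, and let $b\in E_j$ with $v(b)\ge-r$. Let $X_\alpha$ be the residue class of $\alpha(b)\varpi^r$. Then $X_{\gamma\alpha}=\zeta_\gamma^{-r}X_\alpha^{q^{\deg\gamma}}$, and $b$ is generic if and only if $X_\alpha\ne X_1$ for all $\alpha\in S_j$. We study the sheaf $\cL=\cL(X_1\Phi_j)$ on $Y\times V_r$. Its fibres over $Y$ are quadratic sheaves, as considered in \cite{Takeuchi} and used in \cite{Oni}. We need to control them in a family. Let $\cB$ be the sheaf on $Y\times V_r\times V_r$ given by
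\[
\cB(a,a')=\cL(a+a')\otimes\cL(a)^{-1}\otimes\cL(a')^{-1}.
\]

Let $\Omega$ be a set of pairs with $r(\alpha,\beta)=r$ which is symmetric, $\Gamma$-stable, and a union of products of blocks. Let $V_\Omega\subset V_r$ be the subspace with coordinates indexed by the $\beta$ with $(1,\beta)\in\Omega$. The maps $x$ and $u$ respect the decomposition of $V_r$ given by $\Omega$ and its complement, so $\Phi_j$ is the sum of its restrictions to the two summands.

\subsection{The radical}

\begin{lm}\label{lm:polar}
\begin{itemize}
\item[(i)] $\cB\cong\cL\bigl(\sum_{\alpha\in S_j}(X_\alpha-X_1)\,x_\alpha(a)\,u_\alpha(a')\bigr)$.
\item[(ii)] Let $\Omega$ be the set of pairs with $r(\alpha,\beta)=r$ and $X_\alpha=X_\beta$. Then $\cL$ is trivial on $Y\times V_\Omega$.
\end{itemize}
\end{lm}
\begin{proof}
Part (i) amounts to the triviality of $\cL(\Psi)$, where
\[
\Psi=\sum_{\alpha\in S_j}\bigl(X_1x_\alpha(a')u_\alpha(a)+X_\alpha x_\alpha(a)u_\alpha(a')\bigr).
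\]

Let $r$ be odd. Since $\zeta_{\gamma^{-1}}^{q^{\deg\gamma}}=\zeta_\gamma^{-1}$, the definition of $c_\gamma$ gives $c_{\gamma^{-1}}^{q^{\deg\gamma}}=-\zeta_\gamma^{-r}c_\gamma$. Hence
\[
(X_1c_{\gamma^{-1}})^{q^{\deg\gamma}}=-X_{\gamma1}c_\gamma .
\]
So the term for $\gamma^{-1}$ in the first half of $\Psi$, raised to the power $q^{\deg\gamma}$, cancels the term for $\gamma$ in the second half. This proves (i). On $V_\Omega$, the terms for $\gamma$ and $\gamma^{-1}$ in $X_1\Phi_j$ cancel in the same way. If $\gamma=\gamma^{-1}$ occurs there, then $p$ is odd, $\zeta_\gamma=-1$ and $X_1=X_{\gamma1}=-X_1$, so $X_1=0$. This proves (ii).

Let $r$ be even, and write $N,N'$ for $a,a'$. Consider the rational function
\[
\Theta(z)=\Tr\bigl(\diag(X_\alpha)\,N'A^{-1}NA^{-1}\bigr)=\Tr\bigl(\diag(X_\alpha)\,\widetilde N'\widetilde A^{-1}\widetilde N\widetilde A^{-1}\bigr).
\]
By the rules defining $V_r$ and $V_0$, it is a function of $z^e$, its poles lie in $z^e=1$, and $\Theta(\infty)=\Theta(0)^q$. In each term of the trace the two factors $\widetilde A^{-1}$ belong to different blocks. So the pole at $z=1$ is simple, and \eqref{eq:cramer} gives $((1-z)\Theta)(1)=-\Psi$. Therefore $\Theta=\Theta(\infty)-e\Psi/(1-z^e)$, and
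\[
e\Psi=\Theta(0)^q-\Theta(0).
\]
As $\Theta(0)$ is a regular function on $Y\times V_r\times V_r$ and $p\nmid e$, this proves (i). For (ii), let $N\in V_\Omega$ and $R=NA^{-1}$. Apply the same argument to the sum of $X_\alpha R_{\alpha\beta}R_{\beta\alpha}$ over the unordered pairs in $\Omega$. Its polar coefficient at $z=1$ is $X_1\Phi_j$.
\end{proof}

\begin{lm}\label{lm:kernels}
The kernels of $x$ and $u$ are constant finite groups over $Y$, and they meet trivially. The order of $\ker u$ is $Q^{n_j}$. The order of $\ker x$ is $Q^{|S_j|}$ for even $r$, and $1$ for odd $r$.
\end{lm}
\begin{proof}
Let $r$ be odd. The equations $u_\alpha=0$ with $\|\alpha\|<f/2$ say that $x_\beta=0$ whenever $\|\beta\|<f/2$. The other $n_j$ equations say that, in the remaining variables, each $x_\beta$ is a non-zero constant times $x_{\beta'}^Q$, for a permutation $\beta\mapsto\beta'$. They have $Q^{n_j}$ solutions.

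Let $r$ be even. By \eqref{eq:system}, $\ker x$ has order $Q^{|S_j|}$. So it consists of the matrices $Ag$ with $g\in V_r$ constant. By \eqref{eq:cramer}, $u(N)=0$ if and only if $\widetilde N\widetilde A^{-1}$ is regular at $z=1$. Using the symmetry under the elements of degree $0$, this says that $R=NA^{-1}$ lies in $V_r$ and that its first column vanishes at $z=1$. Conversely, $RA\in V_r$ for any such $R$. These conditions on $R$ do not involve $A$, so $\ker u$ is constant.

Let $a_\beta$ be the coordinates of $R$. By \eqref{eq:coords}, the conditions are $a_\beta=0$ for $\pos\beta\ne0$, and $a_{\varphi^{-1}\beta}^Q=\zeta_\gamma a_\beta$ for $\beta=\gamma^{-1}1$ with $\deg\gamma=0$. They have $Q^{n_j}$ solutions. A solution has $R_{\alpha\beta}=0$ unless $\pos\alpha=\pos\beta$. Hence for $\beta=\gamma^{-1}1$ as above, $x_\beta(RA)=-P(R)_{1\beta}=(\zeta_\gamma-1)a_\beta$. So $x$ is injective on $\ker u$.
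\end{proof}

Suppose that $b$ is generic. Let $\Rad\subset Y\times V_r$ be the set of $(A,a)$ for which $\cB(a,\cdot)$ is trivial on the fibre over $A$. On each fibre $x$ and $u$ are isogenies, and exactly $\#\ker u$ linear forms $l$ make $\cL(l\circ u)$ trivial. So by Lemma \ref{lm:polar}(i), the fibres of $\Rad$ are groups of order $\#\ker x\cdot\#\ker u$. They contain $\ker x$, and also $\ker u$ because $\cB$ is symmetric. Thus
\begin{equation}\label{eq:rad}
\Rad=\ker x\oplus\ker u .
\end{equation}
The function $\Phi_j$ vanishes on both summands, and $\cB$ is trivial on their product. So $\cL$ is trivial on $\Rad$.

\subsection{Constancy of the Gauss sums}

\begin{prop}\label{prop:gauss}
Let $b$ be generic, and let $\pr\colon Y\times V_r\to Y$ be the projection. Then $R\pr_!\cL\to R\pr_*\cL$ is an isomorphism. Both are a constant sheaf $\cK$ of rank $(\#\ker x\cdot\#\ker u)^{1/2}$, placed in degree $|S_j|$.
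\end{prop}
\begin{proof}
We have $\cL(a'+a)\otimes\cL(a')^{-1}=\cL(a)\otimes\cB(a,a')$. Integrating first over $a'$, the K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
R\pr_!\cL\otimes R\pr_!\cL^{-1}\cong(\pr|_{\Rad})_*\cL\,[-2|S_j|].
\end{equation}
The right side is a shifted constant sheaf, with one line for each section of $\Rad$. The two factors on the left lie in degrees $\ge|S_j|$, as $V_r$ is smooth and affine. So they are sheaves $\cK$ and $\cK^-$ in degree $|S_j|$. They have the same rank, since $\cL$ and $\cL^{-1}$ have the same Euler characteristic on each fibre. Their tensor product is constant and non-zero. Hence both are lisse, and on each component of $Y$ the monodromy acts on them by scalar characters $\chi$ and $\chi^{-1}$.

By duality, $R\pr_*\cL$ is lisse and commutes with base change. So it suffices to show that $H_c\to H$ is injective on a fibre. Its kernel is the left kernel of the cup product $\cK\otimes\cK^-\to\overline{\mathbb Q}_\ell$. Under \eqref{eq:kunneth}, the cup product is the projection to the line indexed by $0$. Translation by an element of $\Rad$ preserves $\cL$ up to isomorphism. It thus induces an automorphism of the fibre of $\cK$ which preserves the kernel. Acting on the first factor of \eqref{eq:kunneth}, these automorphisms permute the lines transitively. So if $\xi$ is in the kernel, all components of $\xi\otimes\xi'$ vanish for every $\xi'$, and $\xi=0$.

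It remains to show $\chi=1$. For odd $r$ the family is constant, so let $r$ be even.

Suppose $p$ is odd. Choose $l,l'\in\bF_p$ with $l^2+l'^2=-1$. The substitution $(a,a')\mapsto(la+l'a',l'a-la')$ changes the sign of $\Phi_j(a)+\Phi_j(a')$. So $\cK^{\otimes2}\cong(\cK^-)^{\otimes2}$ and $\chi^4=1$. On the other hand, $\Phi_j$ is invariant under $(A,N)\mapsto(Ag,Ng)$ for $g\in\GL_m(\bF_{q_0})$, so $\cK$ descends to $\bA^{m-1}$. Therefore $\det\cK$ has $p$-power order. The rank of $\cK$ is a power of $p$, so $\chi$ has $p$-power order, and $\chi=1$.

Suppose $p=2$. Let $c\in E_0^\times$ act on $V_r$ by multiplying $N_{\alpha\beta}$ by the residue class of $\alpha(c)/\beta(c)$. This action preserves $\Phi_j$ and factors through a finite abelian group of odd order. As $E_0/k$ is tame, the character attached to each pair $(\alpha,\beta)$ is non-trivial. Partition the pairs according to the least prime $l$ dividing its order. This decomposes $V_r$ into summands $V_\Omega$, on each of which an $l$-group acts with $0$ as its only fixed point.

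Let $\bF'$ be any finite field over which these data and the sections of $\Rad$ are defined. For $A\in Y(\bF')$ put
\[
\Sigma_\Omega(A)=\sum_{a\in V_\Omega(\bF')}\psi\bigl(\Tr_{\bF'/\bF_q}(X_1\Phi_j(A,a))\bigr).
\]
This is an integer congruent to $1$ modulo $l$, so it is non-zero. It is the Gauss sum of a quadratic form over $\bF_2$. By Lang's theorem, the radical of the associated bilinear form is the fibre of $\Rad$ intersected with $V_\Omega$. So $\Sigma_\Omega(A)^2$ is $\#V_\Omega(\bF')$ times the order of that radical, and by \eqref{eq:rad} it does not depend on $A$. As $l$ is odd, the congruence determines the sign. Hence the Frobenius traces of $\cK$ are constant on $Y(\bF')$ for all such $\bF'$. This forces $\chi=1$.
\end{proof}

\section{Cohomology of $Z$}\label{sec:cohomology}

\subsection{Interior cohomology}

\begin{lm}\label{lm:interior}
Let $\Lambda$ be an irreducible representation of $J$ occurring in $H^{n-1}_!(Z)$, and let $\pi$ be an irreducible smooth representation of $G$ containing $\Lambda$. Then $\pi$ is supercuspidal, and the map \eqref{eq:restriction} is non-zero.
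\end{lm}
\begin{proof}
Let $G^\circ\subset G$ and $M^\circ\subset M$ be defined by $v(\det)=0$, and put $H^\circ=\varinjlim H^{n-1}_c(M^\circ/K')$. This is an admissible representation of $G^\circ$ \cite[\S2.5]{Str}, and $\HLT=\cInd_{G^\circ}^GH^\circ$.

Choose a copy of $\Lambda$ in $H^{n-1}_c(Z)$ which injects into $H^{n-1}(Z)$. The open subspaces $\cA g$, for $g\in J\backslash G^\circ$, are disjoint. So the map $\cInd_J^{G^\circ}\Lambda\to H^\circ$ is injective: this is seen by forgetting supports and restricting to each $\cA g$. Hence $\cInd_J^{G^\circ}\Lambda$ is admissible. Its matrix coefficients are therefore compactly supported \cite{Bus}, and it is a direct summand of $H^\circ$. It follows that $\cInd_J^G\Lambda$ is a direct summand of $\HLT$, with supercuspidal irreducible quotients. As $\pi$ is such a quotient, both claims follow.
\end{proof}

\begin{prop}\label{prop:cohomology}
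Let $\theta$ be a character of $H^1/K$.
\begin{itemize}
\item[(i)] If $\theta$ is not generic, it does not occur in $H^{n-1}_c(Z)$.
\item[(ii)] If $\theta$ is generic and $\sigma$ is irreducible and cuspidal, then $\kappa\otimes\sigma$ has multiplicity $m\,n_D$ in both $H^{n-1}_c(Z)$ and $H^{n-1}_!(Z)$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By \eqref{eq:Ltheta} and Lemma \ref{lm:polar}(ii), we can write $Z_0=Z'\times V_\Omega$ with $V_\Omega\ne0$, such that $\cL_\theta$ is pulled back from $Z'$. As $Z'$ is smooth and affine, $H^i_c(Z_0,\cL_\theta)=0$ for $i<n-1+\dim V_\Omega$.

(ii) We recall from \cite[\S6, \S9]{DL} that an irreducible cuspidal representation of $\GL_m(\bF_{q_0})$ has multiplicity $m$ in both $H^{m-1}_c(Y)$ and $H^{m-1}_!(Y)$. Let $Y^1$ be a connected component of $Y$. Its stabilizer is $\SL_m(\bF_{q_0})$, and all components are isomorphic as $\SL_m(\bF_{q_0})$-varieties.

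For a representation $\Lambda$ of $J/K$, let $\cF_\Lambda$ be the local system on $\bA^{n-1}$ obtained by applying $\Hom_J(\Lambda,-)$ to the direct image of the constant sheaf on $Z$. Let $\pr\colon\bA^{n-1}\to\bA^{m-1}$ be the projection to the coordinates in $I_0$. Then $\cF_{\kappa\otimes\sigma}=\cF_\kappa\otimes\cF_\sigma$, and $\cF_\sigma$ is pulled back along $\pr$.

The direct image of $\cL_\theta$ on $Z/J^1=Y\times\bA^{n-m}$ is a sum of $\dim\kappa$ copies of the pullback of $\cF_\kappa$. Apply Proposition \ref{prop:gauss} to each factor of \eqref{eq:Ltheta}, and use Lemma \ref{lm:kernels} and \eqref{eq:index}. We find that $R\pr_!\cF_\kappa=R\pr_*\cF_\kappa$ is a local system of rank $n_D$ in degree $n-m$, which becomes constant on $Y$. It therefore comes from a representation $\sigma_1$ of $\SL_m(\bF_{q_0})$ of dimension $n_D$. For every $\sigma$, cuspidal or not, we obtain
\begin{equation}\label{eq:descent}
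\Hom_J\bigl(\kappa\otimes\sigma,H^{n-1}_?(Z)\bigr)=\Hom_{\SL_m(\bF_{q_0})}\bigl(\sigma_1\otimes\sigma,H^{m-1}_?(Y^1)\bigr),\qquad ?\in\{c,!\}.
\end{equation}
So it is enough to show that $\SL_m(\bF_{q_0})$ acts trivially in $\sigma_1$.

Suppose it does not. Let $U$ be the unipotent radical of the stabilizer of a line. Its conjugates generate $\SL_m(\bF_{q_0})$, so $\sigma_1$ contains a non-trivial character of $U$. A cuspidal representation $\sigma_0$ of $\GL_m(\bF_{q_0})$ contains all non-trivial characters of $U$. Hence $\sigma_1^\vee\otimes\sigma_0$ has non-zero $U$-fixed vectors. So there is an irreducible non-cuspidal $\sigma$ with $\Hom_{\SL_m(\bF_{q_0})}(\sigma_1\otimes\sigma,\sigma_0)\ne0$. By \eqref{eq:descent}, $\kappa\otimes\sigma$ occurs in $H^{n-1}_!(Z)$. By Lemma \ref{lm:interior}, an irreducible quotient of $\cInd_J^G(\kappa\otimes\sigma)$ is then supercuspidal. This contradicts Proposition \ref{prop:types}(iii).
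\end{proof}

\subsection{The group $\cJ$}
We have $\cJ\cap G=J$. Let $\overline\cJ$ be the image of $\cJ$ in $D^\times\times W_k$.

\begin{lm}\label{lm:stabilizer}
The index of $\overline\cJ$ in $D^\times\times W_k$ is at most $[D^\times:L^\times J^1_D]\cdot n/|\Aut\fd|$.
\end{lm}
\begin{proof}
The elements $w\in W_k$ which preserve $L$ and all $E_j$ form a subgroup of index $n/|\Aut\fd|$. Such a $w$ acts on $B$ through its actions on $C^\flat$ and $\breve L$. This action preserves every $v_t$, is compatible with $\ev$, and is compatible with $\Res$ up to a unit. Conjugation by $w$ permutes $I$, fixes $1$, and preserves $r$ and $\pos$. So transport of structure by $w$ preserves $\cA$. It uses an identification of $w^*\cE$ with $\cE$, which differs from the standard one by an element of $D^\times$. Hence it is the action of an element of $\bG$ above $w$. The component of this element in $G$ lies in $\Aut\fd$, and so normalizes $K$.

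It remains to show $L^\times J^1_D\subset\overline\cJ$. For $c\in L^\times$, the map $h\mapsto c^{-1}hc$ multiplies entries and periods by units, so it preserves $\cA$. Also $c$ normalizes $K$.

Now let $g'\in J^1_D$. Put $T(a)=v^a(\tau)$, so that $T(a)=q^a/(Q-1)$ for $0\le a\le f$, and $T(a+f)=T(a)+1$. If $g'_{\alpha\beta}$ has size $i/f$ and $a=\pos\alpha$, then $a+i\equiv\pos\beta$ modulo $f$, and
\[
v_1(g'_{\alpha\beta})=T(a+i)-T(a),\qquad v_*(g'_{\alpha\beta})=T(i)-T(0).
\]
As $i\ge fr(\alpha,\beta)/2$, the second formula shows $g'\in\mathfrak J$. So we only need to see that $g'$ preserves $\bD$. Its matrix on the fibre of $\cE$ at $x_C$ is congruent to $1$, and its entries have valuation at least $v_1(g'_{\alpha\beta})$. Thus it suffices to prove
\begin{equation}\label{eq:stable}
\rho_\alpha+T(a+i)-T(a)\ge\rho_\beta .
\end{equation}
The left side is at least $\mu(r')$, where $r'=\max(r(\alpha),r(\alpha,\beta))\ge r(\beta)$. This settles \eqref{eq:stable} unless $r'=r(\beta)=2s+1$.

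Suppose $r(\alpha)=2s+1$. It is enough to show that $\varepsilon_{\|a+1\|}-\varepsilon_{\|a\|}\le T(a+1)-T(a)$ for $0\le a<f$. The right side is $q^a(q-1)/(Q-1)$. The left side is $\le0$ if $a<f/2$. Otherwise it equals $\varepsilon_{f-a-1}-\varepsilon_{f-a}$, which is less than $(q-1)q^{a-f}$.

Suppose $r(\alpha,\beta)=2s+1$. Then $i=fs+i'$ with $i'\ge f/2$, and it is enough to show $T(a+i')-T(a)\ge\varepsilon_{\|a+i'\|}$. If $a+i'\ge f$, the left side is at least $T(f)-T(f-1)\ge1/2$. Otherwise, since $i'\ge f/2$,
\[
T(a+i')-T(a)=q^a\,\frac{q^{i'}-1}{Q-1}\ge q^a\varepsilon_{f-i'}\ge\varepsilon_{f-i'-a}=\varepsilon_{\|a+i'\|}.\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Since $G$ is normal in $\bG$ and $\cJ\cap G=J$, the target of \eqref{eq:restriction} has dimension
\[
[D^\times\times W_k:\overline\cJ]\cdot\dim\Hom_J(H^{n-1}_c(Z),\pi).
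\]
If $\pi$ does not belong to $\fd$, this is zero by Proposition \ref{prop:cohomology}(i).

Suppose that $\pi$ belongs to $\fd$. By Propositions \ref{prop:types}(iii) and \ref{prop:cohomology},
\[
\dim\Hom_J(H^{n-1}_c(Z),\pi)\le\frac{|\Aut\fd|}m\cdot m\,n_D .
\]
By Lemma \ref{lm:stabilizer} and \eqref{eq:dimJL}, the target of \eqref{eq:restriction} therefore has dimension at most $n\dim\JL(\pi)$. By \eqref{eq:NALT}, the source is an irreducible representation of $D^\times\times W_k$ of dimension $n\dim\JL(\pi)$. Finally, $\pi$ contains some $\kappa\otimes\sigma$ with $\sigma$ cuspidal. So the map is non-zero, by Proposition \ref{prop:cohomology}(ii) and Lemma \ref{lm:interior}. Hence it is an isomorphism.
\end{proof}

\end{document}
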